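\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage[colorlinks=true, citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{prob}{Problem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\U}{\operatorname{U}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\LSpec}{\operatorname{Spec}_L}
\newcommand{\Trace}{\operatorname{Trace}}
\newcommand{\SingSupp}{\operatorname{SingSupp}}
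\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{On the size of the inaudible part of the length spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
How much does the Laplace spectrum of a closed Riemannian manifold know about the set of lengths of its closed geodesics? We show that it does not even know whether this set is countable. In every dimension $n\geq 11$ we determine exactly which compact sets of lengths can be hidden from the spectrum. A compact set $K\subset(0,\infty)$ lies in the length spectrum of some closed manifold if and only if it has upper box dimension zero. For every such $K$ there are isospectral $n$-manifolds $M_1$ and $M_2$ such that $K$ lies in the length spectrum of $M_2$, while the length spectrum of $M_1$ is discrete, grows polynomially and contains no rational multiple of any element of $K$.

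We also construct isospectral pairs with discrete length spectra, one growing polynomially and the other faster than any prescribed function, as well as isospectral locally symmetric spaces that are not length-commensurable. In particular, the wave trace can be smooth at almost all of the lengths of a manifold, and at the lengths of all the iterates of a closed geodesic. The examples come from an equivariant isospectrality between the Lie groups $\U(3)$ and $\Sp(1)\times\SO(4)$.
\end{abstract}

\maketitle

\section{Introduction and Proofs of the Main Theorems}

Throughout, Riemannian manifolds are smooth and connected. Two closed Riemannian manifolds are \emph{isospectral} if their Laplacians on functions have the same eigenvalues with the same multiplicities. The \emph{length spectrum} $\LSpec(M)$ is the set of lengths of the non-constant closed geodesics of $M$, iterates included and multiplicities ignored. The Laplacian is the quantum counterpart of the geodesic flow, and this has long motivated the following problem (see \cite{Sut2, Plaut, Zelditch}).

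\begin{prob}\label{prob:Lengths}
Do isospectral closed manifolds have the same length spectrum?
\end{prob}

\noindent
The answer is positive for hyperbolic surfaces \cite{Huber}, for locally symmetric spaces of the non-compact type \cite{DKV, PR}, and for the pairs produced by Sunada's method \cite{Sunada}. Gordon \cite{Gordon1} showed that the \emph{multiplicities} of the lengths can differ, but in her examples the underlying sets agree.

The usual approach to Problem~\ref{prob:Lengths} is through the \emph{Poisson relation} of Chazarain \cite{Chazarain} and Duistermaat and Guillemin \cite{DuGu} (cf.\ \cite{CdV}):
\begin{equation}\label{eqn:Poisson}
\SingSupp \big(\Trace (e^{-it\sqrt{\Delta}})\big) \subseteq \{0\}\cup\pm\LSpec(M).
\end{equation}
Following \cite{KV}, we call a length \emph{silent} if the wave trace is smooth near it. By \eqref{eqn:Poisson}, a length of $M$ that is missing from some manifold isospectral to $M$ is silent.

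\begin{prob}\label{prob:Poisson}
Can a closed manifold have silent lengths, and if so, how many?
\end{prob}

\subsection{The Trace Formula and Cancellations}
The trace formula of \cite{DuGu} shows that a length can be silent only through a degeneracy, or through a cancellation among closed geodesics of that length. Neither occurs for a generic metric. Sutton \cite{Sut2} proved that there are no silent lengths for a generic bi-invariant metric on a compact Lie group, nor for any bi-invariant metric on a large class of such groups. He also found symmetric spaces in which the Morse indices leave room for cancellation. For billiards, Koval and Vig \cite{KV} produced cancellation to any prescribed finite order at one length.

Such cancellations look like accidents that affect one length at a time. Moreover, if the Morse indices of two closed geodesics differ by two, one expects those of their second iterates to differ by four, and the cancellation to disappear. So even if Problem~\ref{prob:Lengths} has a negative answer, one might expect the coarse features of the length spectrum to be audible. To make this precise, put
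$$N_M(T)=\#\big(\LSpec(M)\cap(0,T]\big).$$
We say that $\LSpec(M)$ is \emph{discrete} if $N_M(T)$ is finite for all $T$, and that it has \emph{polynomial growth} if $N_M(T)=O(T^C)$ for some $C$. Schmidt and Sutton \cite{SS} showed that discreteness holds for real analytic metrics and can fail for smooth ones. Following Prasad and Rapinchuk \cite{PR}, two manifolds are \emph{length-commensurable} if the sets $\Q\cdot\LSpec$ agree.

\begin{prob}\label{prob:Coarse}
Does the Laplace spectrum determine whether the length spectrum is discrete, or countable? Does it determine the growth rate of $N_M$? Are isospectral manifolds length-commensurable?
\end{prob}

\subsection{How Much of the Length Spectrum Can Be Hidden?}
We answer every part of Problem~\ref{prob:Coarse} in the negative. For a bounded set $K\subset\R$, let $\cov(K,\eta)$ be the least number of closed intervals of length $\eta$ needed to cover $K$. Recall that $K$ has \emph{upper box dimension zero} if $\cov(K,\eta)=O(\eta^{-a})$ as $\eta\to0$, for every $a>0$. Our main result says that any compact set that can consist of lengths at all can consist of inaudible lengths.

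\begin{thm}\label{thm:Main}
Let $n\geq 11$ and let $K\subset(0,\infty)$ be compact. The following are equivalent.
\begin{enumerate}
\item $K$ is contained in the length spectrum of some closed Riemannian manifold.
\item $K$ has upper box dimension zero.
\item There are isospectral closed $n$-manifolds $M_1$ and $M_2$ such that
\begin{enumerate}
\item $K\subseteq\LSpec(M_2)$;
\item $\LSpec(M_1)$ is discrete and has polynomial growth;
\item no rational multiple of an element of $K$ lies in $\LSpec(M_1)$.
\end{enumerate}
\end{enumerate}
\end{thm}

\noindent
For instance, $K$ may be the Cantor set $\{1+\sum_{j\geq1} b_j2^{-j^2}: b_j\in\{0,1\}\}$. Discreteness of both length spectra does not rescue the growth rate.

\begin{thm}\label{thm:Growth}
Let $n\geq 11$ and let $F:(0,\infty)\to(0,\infty)$ be any non-decreasing function. There are isospectral closed $n$-manifolds $M_1$ and $M_2$, both with discrete length spectrum, such that $\LSpec(M_1)$ has polynomial growth and $N_{M_2}(T)\geq F(T)$ for all large $T$.
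\end{thm}

Length-commensurability fails already among locally symmetric spaces.

\begin{thm}\label{thm:Symmetric}
For every $n\geq10$ there are isospectral closed locally symmetric $n$-manifolds $X_1$ and $X_2$, and a length of $X_2$ no rational multiple of which is a length of $X_1$.
\end{thm}

Combining these statements with \eqref{eqn:Poisson}, we obtain the following answer to Problems~\ref{prob:Lengths}, \ref{prob:Poisson} and \ref{prob:Coarse}.

\begin{cor}
Let $n\geq 11$.
\begin{enumerate}
\item The Laplace spectrum of a closed $n$-manifold $M$ determines none of the following: the set $\Q\cdot\LSpec(M)$; whether $\LSpec(M)$ is discrete; whether it is countable; and, when it is discrete, its exponential growth rate $\limsup_{T\to\infty}T^{-1}\log N_M(T)$.
\item There is a closed $n$-manifold with uncountably many lengths, all but countably many of which are silent.
\item There are closed $n$-manifolds with discrete length spectrum for which the proportion of non-silent lengths in $(0,T]$ tends to zero faster than any prescribed rate.
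\item There is a closed locally symmetric $n$-manifold with a closed geodesic all of whose iterates have silent length.
\end{enumerate}
\end{cor}

\subsection{Proofs of Theorems~\ref{thm:Main}, \ref{thm:Growth} and \ref{thm:Symmetric}}\label{SubSec:Proofs}
We describe the examples and deduce the theorems from several statements that are proved in later sections.

Consider the nine-dimensional groups
$$G_1=\U(3)\qquad\text{and}\qquad G_2=\Sp(1)\times\SO(4).$$
Identify the standard maximal torus $\T$ of each with $\R^3/2\pi\Z^3$ (see Appendix~\ref{App:Roots}), and let $g_i$ be the bi-invariant metric on $G_i$ that restricts to the Euclidean metric on $\T$. The half-sums of the positive roots are $\rho_1=(1,0,-1)$ and $\rho_2=(1,1,0)$. The torus $(\R/2\pi\Z)^2$ acts isometrically on $G_i$ by
$$\psi_{s,t}(g)=\exp(s\rho_i)\,g\,\exp(t\rho_i).$$
Given $\omega\in\R/2\pi\Z$, we set
\begin{equation}\label{eqn:st}
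s=\tfrac{1}{\sqrt2}\cos\omega,\qquad t=\tfrac1{\sqrt2}\sin\omega,\qquad \psi=\psi_{s,t},
\end{equation}
and we call $\omega$ \emph{admissible} if $s/\pi$ and $t/\pi$ are irrational. All but countably many $\omega$ are admissible. Let
$$X_i=(\R\times G_i)/\big((\theta,g)\sim(\theta+1,\psi(g))\big),$$
with the locally symmetric metric $d\theta^2+g_i$. Finally, let $S=\R/\Z$. Given positive smooth functions $m,f_1,f_2$ on $S$, let $M_i$ be the eleven-dimensional manifold $S\times X_i$ with the metric
\begin{equation}\label{eqn:Metric}
m(r)^2\,dr^2+\frac{d\theta^2}{f_1(r)}+\frac{g_i}{f_2(r)}.
\end{equation}

\begin{prop}\label{prop:Isospectral}
For all $\omega,m,f_1,f_2$, the manifolds $X_1$ and $X_2$ are isospectral, and so are $M_1$ and $M_2$.
\end{prop}

\begin{proof}
See Section~\ref{SubSec:Isospectral}.
\end{proof}

For $(\nu,d)\in[0,\infty)^2\setminus\{0\}$, define a function on $S$ by
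$$E_{\nu,d}=\frac{\nu^2}{f_1}+\frac{d^2}{f_2}.$$
The lengths that we will hide are the following ones.

\begin{prop}\label{prop:Hidden}
Let $\nu$ be a positive integer and let $d^2=\nu^2$ or $d^2=\nu^2+4\pi^2$. Then the square root of every critical value of $E_{\nu,d}$ lies in $\LSpec(M_2)$.
\end{prop}

\begin{proof}
See Section~\ref{SubSec:Types}.
\end{proof}

These lengths do not depend on $m$ or $\omega$, so we are free to use $m$ and $\omega$ to control the other closed geodesics.

\begin{dfn}
The map $f=(f_1,f_2):S\to(0,\infty)^2$ is an \emph{oval} if it is a smooth embedding with nowhere vanishing curvature. An oval is \emph{tame} if every $E_{\nu,d}$ has finitely many critical points.
\end{dfn}

\begin{prop}\label{prop:Counting}
Let $f$ be an oval and let $m=a_1f_1+a_2f_2$ with $a_1,a_2>0$.
\begin{enumerate}
\item For almost every $(a_1,a_2,\omega)$, the set $\LSpec(M_1)$ is discrete and has polynomial growth.
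\item If $f$ is tame and $\omega$ is admissible, then $\LSpec(M_2)$ is discrete for almost every $(a_1,a_2)$.
\end{enumerate}
\end{prop}

\begin{proof}
See Sections~\ref{SubSec:Polynomial} and \ref{SubSec:Discrete}.
\end{proof}

Convexity of the curve $(f_1,f_2)$ does not force convexity of the curve $(1/f_1,1/f_2)$, so the critical sets of the functions $E_{\nu,d}$ can be very complicated.

\begin{lem}\label{lem:OvalCantor}
For each $A>0$ there is a $\delta>0$ with the following property. If $\Sigma\subseteq[0,\delta]$ is compact, has upper box dimension zero and satisfies $\cov(\Sigma,\eta)\leq A\eta^{-1/8}$ for $0<\eta\leq1$, then there is an oval for which every element of $1+\Sigma$ is a critical value of $E_{1,1}$.
\end{lem}

\begin{lem}\label{lem:OvalGrowth}
Put $\nu_j=2^{j^2}$ and $d_j^2=\nu_j^2+4\pi^2$. For any sequence of positive integers $Z_j$ there is a tame oval such that, for all large $j$, the function $E_{\nu_j,d_j}$ has at least $Z_j$ distinct critical values in $(0,4\nu_j^2]$.
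\end{lem}

\noindent
Both lemmas are proved in Section~\ref{Sec:Ovals}.

To pass to higher dimensions we multiply both members of a pair by the same flat torus. This preserves isospectrality. The lengths of a product are the non-zero numbers $\sqrt{L^2+L'^2}$, where $L$ and $L'$ are lengths of the factors or zero. So no length is lost, and discreteness and polynomial growth are preserved.

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Clearly (3) implies (1).

Suppose $K\subseteq\LSpec(M)$ for a closed manifold $M$, and choose an integer $l$ so large that $\max K/l$ is less than half of the injectivity radius of $M$. Consider the function $l\sum_{j\in\Z/l}\operatorname{dist}(p_j,p_{j+1})^2$ on $M^l$. It is smooth near the compact set where consecutive points are at distance at most $\max K/l$. Subdividing a closed geodesic of length $L\in K$ into $l$ equal parts gives a critical point in this set, with value $L^2$. By Yomdin's quantitative Sard theorem \cite{Yomdin, YC}, the critical values that a $C^k$ function of $N$ variables takes on a compact set have upper box dimension at most $N/k$. Since $k$ is arbitrary, (1) implies (2).

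Now assume (2), with $K$ non-empty. The set $K/K$ of ratios is compact and has upper box dimension zero, so it is nowhere dense. Therefore we can choose nested families of $2^j$ disjoint closed intervals in $[1,2]$ of length at most $2^{-j^2}$, with two intervals inside each interval of the previous family, such that no ratio of points from different intervals lies in $K/K$. The resulting Cantor set $J$ has upper box dimension zero, and
\begin{equation}\label{eqn:Ratios}
(J/J)\cap(K/K)=\{1\}.
\end{equation}
The compact set $K'=J\cdot K$ also has upper box dimension zero. For small $\ell>0$ put
$$\Sigma_\ell=\bigcup_{\nu\geq1}\Big\{\Big(\frac{L}{\nu\ell}\Big)^2-1 \;:\; L\in K'\cap[\nu\ell,(\nu+1)\ell]\Big\}.$$
There is a constant $C$, independent of $\ell$, such that $\Sigma_\ell\subseteq[0,C\ell]$ and each set in the union is a $C$-Lipschitz image of $K'\cap[\nu\ell,(\nu+1)\ell]$. Hence $\cov(\Sigma_\ell,C\eta)\leq3\cov(K',\eta)$. Indeed, an interval of length $\eta\leq\ell$ meets at most three of the intervals $[\nu\ell,(\nu+1)\ell]$, and for $\eta>\ell$ the left side equals one. So the constant $A$ in Lemma~\ref{lem:OvalCantor} can be chosen independently of $\ell$, and the lemma applies to $\Sigma_\ell$ once $\ell$ is small enough.

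Fix such an $\ell$ and the resulting oval. Since $E_{\nu,\nu}=\nu^2E_{1,1}$, Proposition~\ref{prop:Hidden} gives $\ell^{-1}K'\subseteq\LSpec(M_2)$. Choose $m$ and $\omega$ by Proposition~\ref{prop:Counting}(1), rescale, and multiply by a flat torus. We obtain isospectral $n$-manifolds, still denoted $M_1$ and $M_2$, that satisfy (b) and have $J\cdot K\subseteq\LSpec(M_2)$.

By \eqref{eqn:Ratios}, the sets $cK$ with $c\in J$ are pairwise disjoint. There are uncountably many of them, so one of them misses the countable set $\Q\cdot\LSpec(M_1)$. Rescaling both manifolds so that lengths are divided by this $c$ gives (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Growth}]
Apply Lemma~\ref{lem:OvalGrowth} with $Z_j\geq F(2\nu_{j+1})$. By Fubini's theorem there is an admissible $\omega$ for which the conclusion of Proposition~\ref{prop:Counting}(1) holds for almost every $(a_1,a_2)$. So we can choose $(a_1,a_2)$ for which the conclusion of part (2) holds as well. If $j$ is large and $2\nu_j\leq T\leq2\nu_{j+1}$, then Proposition~\ref{prop:Hidden} gives $N_{M_2}(T)\geq Z_j\geq F(T)$. Now multiply by a flat torus.
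\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Symmetric}]
Multiply $X_1$ and $X_2$ by $(\R/2\pi\Z)^{n-10}$. By Lemma~\ref{lem:Translation} and Equation~\ref{eqn:Norms} below, $\sqrt2$ is a length of the second product. For admissible $\omega$, they also show that each squared length of the first product has the form $4\pi^2l$ or $\nu^2+p(\omega)+4\pi^2l$. Here $l$ and $\nu$ are integers and $p$ belongs to a fixed countable family of non-constant trigonometric polynomials. For all but countably many $\omega$, none of these squared lengths is rational.
\end{proof}

\subsection{Concluding Remarks}
The groups $G_1$ and $G_2$ are the first members of a family found by An, Yu and Yu \cite{AYY}, who proved that $\U(2l+1)$ and $\Sp(l)\times\SO(2l+2)$ have the same dimension datum in $\SU(4l+2)$; see also \cite{Yu}. Through the method of \cite{Sut1} this gives isospectral homogeneous spaces. A closely related factorization of the squared Vandermonde determinant appears in work of Edelman and La Croix \cite{EL}. We use the groups themselves as fibers, and we need an equivariant identity of the same kind, which we prove directly. Transplanting fiber by fiber is a familiar device; compare \cite{Ejiri, Gordon2, Schueth}.

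The silent lengths come from the two sides of that identity having different numbers of terms. The Weyl group of $G_1$ has order six and that of $G_2$ has order eight. The two extra terms cancel in the spectrum, for $\psi$ and for all of its powers. Nevertheless, they correspond to two totally geodesic flat tori in $X_2$ that have no counterpart in $X_1$. The warping in \eqref{eqn:Metric} is tuned to closed geodesics in these tori.

We point out the limits of our results. The metrics in Theorems~\ref{thm:Main} and \ref{thm:Growth} are smooth but not analytic. For an uncountable $K$ this is unavoidable, by \cite{SS}. The fast growth in Theorem~\ref{thm:Growth} comes from tight clusters of lengths and not from chaotic dynamics, so we do not decide whether the topological entropy of the geodesic flow is audible. Nor do we decide whether \emph{every} length of a closed manifold can be silent, a possibility raised by Colin de Verdi\`ere (see \cite{KV}). We have not tried to optimize the dimension.

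\medskip
\noindent
{\bf Structure of the Paper.}
In Section~\ref{Sec:Groups} we prove Proposition~\ref{prop:Isospectral} and compute the translation lengths of the powers of $\psi$. In Section~\ref{Sec:Geodesics} we describe the closed geodesics of $M_1$ and $M_2$ and prove Propositions~\ref{prop:Hidden} and \ref{prop:Counting}. The ovals are constructed in Section~\ref{Sec:Ovals}. The root data are collected in Appendix~\ref{App:Roots}.

\section{An Equivariantly Isospectral Pair of Lie Groups}\label{Sec:Groups}

Let $W_i$ be the Weyl group of $G_i$. It acts on $\R^3$ by signed permutations. Put
\begin{gather*}
Y_1=(s+t,s+t,0),\qquad Y_2=(s-t,s-t,0),\\
Y_3=(s,t,s+t),\qquad Y_4=(s,t,s-t),\qquad Y_0=(s+t,s-t,0).
\end{gather*}
Table~\ref{tab:Weyl} lists the vectors $s\rho_i+t\,w\rho_i$ for $w\in W_i$. Up to signed permutations, they are $Y_1,\dots,Y_4$ for $G_1$ and $Y_0,\dots,Y_4$ for $G_2$.

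\subsection{The Spectra}\label{SubSec:Isospectral}

\begin{lem}\label{lem:Equivariant}
There is a unitary operator $\mathcal U:L^2(G_1)\to L^2(G_2)$ that intertwines the Laplacians, and intertwines the operators $\psi_{s,t}^*$ for all real $s$ and $t$.
\end{lem}

\begin{proof}
Let $G=G_i$ and drop the index. The irreducible representations $V_\mu$ of $G$ are indexed by the strictly dominant vectors $\mu\in\Z^3$, where $\mu-\rho$ is the highest weight. By the Peter--Weyl theorem, $L^2(G)$ is the sum of the spaces of matrix coefficients of the $V_\mu$. The Laplacian acts on the space belonging to $\mu$ by the scalar $|\mu|^2-|\rho|^2=|\mu|^2-2$. The trace of $\psi_{s,t}^*$ on this space is $\chi_\mu(\exp s\rho)\,\chi_\mu(\exp t\rho)$, where $\chi_\mu$ is the character of $V_\mu$.

For both groups, the positive roots take the values $1,1,2$ on $\rho$. So Weyl's character formula reads
$$\chi_\mu(\exp s\rho)=\frac{A_\mu(s)}{\delta(s)},\qquad A_\mu(s)=\sum_{w\in W}\sgn(w)e^{is\langle w\mu,\rho\rangle},$$
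with the same denominator $\delta(s)=(2i)^3\sin^2(s/2)\sin s$ in both cases. For an integer $N$ put
$$\Theta_N(Y)=\sum_{\mu\in\Z^3,\ |\mu|^2=N}e^{i\langle\mu,Y\rangle}.$$
This function is invariant under all signed permutations of $Y$. The product $A_\mu(s)A_\mu(t)$ is $W$-invariant in $\mu$ and vanishes when $\mu$ is singular. Hence $\delta(s)\delta(t)$ times the trace of $\psi_{s,t}^*$ on the $(N-2)$-eigenspace equals
$$\frac1{|W|}\sum_{\mu\in\Z^3,\ |\mu|^2=N}A_\mu(s)A_\mu(t)=\sum_{w\in W}\sgn(w)\,\Theta_N(s\rho+t\,w\rho).$$
By Table~\ref{tab:Weyl}, the right side is
$$\Theta_N(Y_1)-\Theta_N(Y_2)-2\Theta_N(Y_3)+2\Theta_N(Y_4)$$
for both groups, because the two terms $\pm\Theta_N(Y_0)$ that occur for $G_2$ cancel. Thus the two eigenspaces have the same character as representations of $(\R/2\pi\Z)^2$ wherever $\delta(s)\delta(t)\neq0$, and by continuity everywhere. They are therefore unitarily equivalent, and we take $\mathcal U$ to be the sum of these equivalences.
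\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Isospectral}]
Functions on $M_i$ are functions $u$ on $S\times\R\times G_i$ with $u(r,\theta+1,\psi(g))=u(r,\theta,g)$. The volume density is $m\kappa$ times the product density, where $\kappa=f_1^{-1/2}f_2^{-9/2}$. The Laplacian is
$$-\frac1{m\kappa}\,\partial_r\Big(\frac{\kappa}{m}\,\partial_r\Big)-f_1\,\partial_\theta^2+f_2\,\Delta_{G_i}.$$
So applying $\mathcal U$ in the variable $g$ gives a unitary operator $L^2(M_1)\to L^2(M_2)$ that intertwines the Laplacians. The same argument without the variable $r$ applies to $X_1$ and $X_2$.
\end{proof}

\subsection{The Translation Lengths}
From now on $s$ and $t$ are given by \eqref{eqn:st}. Then
\begin{equation}\label{eqn:Norms}
|Y_0|^2=1,\qquad |Y_1|^2,\,|Y_2|^2=1\pm\sin2\omega,\qquad |Y_3|^2,\,|Y_4|^2=1\pm\tfrac12\sin2\omega .
\end{equation}
Let $\mathscr D_i$ be the set of pairs $(\nu,d)$, with $\nu\geq0$ an integer, for which there is a possibly constant geodesic $c:\R\to G_i$ of speed $d$ with $c(\tau+1)=\psi^\nu(c(\tau))$ for all $\tau$. The lengths of $X_i$ are exactly the non-zero numbers $\sqrt{\nu^2+d^2}$ with $(\nu,d)\in\mathscr D_i$.

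\begin{lem}\label{lem:Translation}
For every $\omega$,
\begin{align*}
\mathscr D_1&\supseteq\{(\nu,|\nu Y_j+v|):\ \nu\in\Z_{\geq0},\ v\in2\pi\Z^3,\ 1\leq j\leq4\},\\
\mathscr D_2&\supseteq\{(\nu,|\nu Y_j+v|):\ \nu\in\Z_{\geq0},\ v\in2\pi\Z^3,\ 0\leq j\leq4\}.
\end{align*}
If $\omega$ is admissible, both inclusions are equalities.
\end{lem}

\begin{proof}
Write $c(\tau)=g\exp(\tau X)$, and put $A=\exp(\nu s\rho)$ and $B=\exp(\nu t\rho)$. The condition $c(\tau+1)=Ac(\tau)B$ for all $\tau$ is equivalent to
\begin{equation}\label{eqn:Translation}
\Ad(B)X=X\qquad\text{and}\qquad g^{-1}Ag=\exp(X)B^{-1}.
\end{equation}
If $g$ normalizes $\T$, then $g^{-1}Ag=\exp(\nu s\,w\rho)$ for the corresponding $w\in W$. In that case the solutions $X\in\R^3$ of \eqref{eqn:Translation} are the elements of $\nu(s\,w\rho+t\rho)+2\pi\Z^3$. Since signed permutations preserve both the norm and the lattice, Table~\ref{tab:Weyl} gives the two inclusions.

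Conversely, suppose that $\omega$ is admissible and that \eqref{eqn:Translation} holds. If $\nu=0$, then $\exp X=e$, so $X$ is conjugate to an element of $2\pi\Z^3$. If $\nu\geq1$, then $A$ and $B$ are regular elements, that is, their centralizers have identity component $\T$. The first equation puts $X$ in the Lie algebra of $\T$. The second then gives $g^{-1}Ag\in\T$. So $g\T g^{-1}$ centralizes $A$, and hence $g$ normalizes $\T$.
\end{proof}

\section{Counting the Closed Geodesics}\label{Sec:Geodesics}

In this section $C$ and $c$ denote positive constants that depend only on $f$ and $m$.

\subsection{Three Types of Closed Geodesics}\label{SubSec:Types}
A unit speed geodesic of \eqref{eqn:Metric} on the cover $S\times\R\times G_i$ has two conserved momenta $x\in\R$ and $y\geq0$. Its $\theta$-component satisfies $\dot\theta=xf_1(r)$. Its $G_i$-component runs along a geodesic of $g_i$ with speed $yf_2(r)$. Its $r$-component is the motion of a particle in a potential:
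$$m(r)^2\dot r^2+V(r)=1,\qquad V=x^2f_1+y^2f_2.$$
Reversing the orientation if necessary, we assume $x\geq0$. If the geodesic projects to a closed geodesic of length $L$ in $M_i$, then $r$ is $L$-periodic and
\begin{equation}\label{eqn:Closing}
(\nu,d):=\int_0^L\big(xf_1(r(\tau)),\,yf_2(r(\tau))\big)\,d\tau\ \in\ \mathscr D_i .
\end{equation}
In particular $\nu,d\leq CL$. A periodic motion $r$ is of one of three types.

\medskip
\noindent
{\bf Type I (equilibria).} Here $r\equiv r_0$, with $V(r_0)=1$ and $V'(r_0)=0$. By \eqref{eqn:Closing} we have $E_{\nu,d}(r_0)=L^2$ and $E_{\nu,d}'(r_0)=-L^2V'(r_0)=0$. So $L^2$ is a critical value of $E_{\nu,d}$.

Conversely, let $(\nu,d)\in\mathscr D_i\setminus\{0\}$ be realized by a geodesic $c$ in $G_i$, and let $r_0$ be a critical point of $E_{\nu,d}$. Then $\tau\mapsto(r_0,\nu\tau,c(\tau))$, $0\leq\tau\leq1$, projects to a closed geodesic of length $E_{\nu,d}(r_0)^{1/2}$.

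\begin{proof}[Proof of Proposition~\ref{prop:Hidden}]
Apply the preceding paragraph and Lemma~\ref{lem:Translation} with $j=0$, taking $v=0$ or $v=(0,0,2\pi)$. Since $|Y_0|=1$ and the last coordinate of $Y_0$ vanishes, $d^2$ equals $\nu^2$ or $\nu^2+4\pi^2$.
\end{proof}

\noindent
{\bf Type II (rotations).} Here $\max V<1$, and $r$ winds $q$ times around $S$, where $1\leq q\leq CL$. Then
$$L=q\int_S\frac{m\,dr}{\sqrt{1-V}},\qquad (\nu,d)=-q\,\nabla_{(x,y)}\int_Sm\sqrt{1-V}\,dr.$$
The last integral is a strictly concave function of $(x,y)$ on the convex set $\{\max V<1\}$, so its gradient is injective. Hence $(\nu,d,q)$ determines $(x,y)$, and therefore $L$. For admissible $\omega$, Lemma~\ref{lem:Translation} shows that there are $O(T^5)$ lengths of Type II in $(0,T]$.

\medskip
\noindent
{\bf Type III (oscillations).} Here $\min V<1<\max V$ and $r$ oscillates between two turning points. From now on we assume that $f$ is an oval. Then for each $\phi\in[0,\pi/2]$ the function
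$$V_\phi=f_1\cos^2\phi+f_2\sin^2\phi$$
has exactly two critical points, both non-degenerate. Let $h_-(\phi)<h_+(\phi)$ be its critical values. We parametrize the momenta of Type III by $(\phi,k)\in[0,\pi/2]\times(0,1)$, setting
$$(x,y)=h^{-1/2}(\cos\phi,\sin\phi),\qquad h=h_-+k^2(h_+-h_-).$$
For a smooth function $\zeta$ on $S$ put
$$\mathcal A[\zeta](\phi,k)=2\int_{\{V_\phi<h\}}\frac{\zeta\,m\,dr}{\sqrt{h-V_\phi}}.$$
The period $P$ of the oscillation, and the integral $D$ of $(xf_1,yf_2)$ over one period, are
$$P=\sqrt h\,\mathcal A[1],\qquad D=(D_1,D_2)=\big(\cos\phi\,\mathcal A[f_1],\ \sin\phi\,\mathcal A[f_2]\big).$$
Thus a closed geodesic of Type III satisfies, for some positive integer $q$,
\begin{equation}\label{eqn:TypeIII}
L=qP(\phi,k)\qquad\text{and}\qquad D(\phi,k)=(\nu,d)/q .
\end{equation}

\begin{lem}\label{lem:Area}
The functions $P$ and $D$ extend smoothly to $[0,\pi/2]\times[0,1)$. They satisfy $P\geq c\,(1+|\log(1-k)|)$ and, for $T\geq1$,
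\begin{align*}
\int_{\R^2}\#\{(\phi,k):P\leq T,\ D=\xi\}\,d\xi&\leq CT^2,\\
\int_{\R}\#\{k:P(\tfrac\pi2,k)\leq T,\ D_2(\tfrac\pi2,k)=\xi\}\,d\xi&\leq CT.
\end{align*}
\end{lem}

\begin{proof}
By the Morse lemma with parameters, there is a smooth family of orientation preserving diffeomorphisms $R(\phi,\cdot):\R/2\pi\Z\to S$ with
$$V_\phi(R(\phi,z))=h_-+(h_+-h_-)\sin^2(z/2).$$
Substituting $r=R(\phi,z)$ and $\sin(z/2)=k\sin u$, we find
\begin{equation}\label{eqn:Elliptic}
\mathcal A[\zeta]=\int_{-\pi/2}^{\pi/2}\frac{\tilde\zeta\big(\phi,2\arcsin(k\sin u)\big)}{\sqrt{1-k^2\sin^2u}}\,du,\qquad \tilde\zeta=\frac{4\,(\zeta m)(R)\,\partial_zR}{\sqrt{h_+-h_-}}.
\end{equation}
The function $\tilde\zeta$ is smooth on a compact set, and it is positive if $\zeta$ is. This gives the smooth extension.

Put $\Lambda=1+|\log(1-k)|$. Since $1-k^2\sin^2u$ is comparable to $(1-k)+\cos^2u$, the integral of $(1-k^2\sin^2u)^{-1/2}$ is comparable to $\Lambda$, and the integral of $(1-k^2\sin^2u)^{-3/2}$ is at most $C/(1-k)$. Hence
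$$P\geq c\Lambda,\qquad|\partial_\phi D|\leq C\Lambda,\qquad|\partial_kD|\leq C/(1-k).$$
Integrating over $\{\Lambda\leq CT\}$, we see that the integral of $|\det dD|$ is at most $CT^2$, and the integral of $|\partial_kD_2(\pi/2,k)|$ is at most $CT$. The area formula completes the proof.
\end{proof}

In particular, $q\leq CL$ in \eqref{eqn:TypeIII}.

\subsection{Polynomial Growth for $M_1$}\label{SubSec:Polynomial}
The oval may be very degenerate, so we count on average. What makes this possible is that, by \eqref{eqn:Norms}, the norms of $Y_1,\dots,Y_4$ move with $\omega$, whereas the norm of $Y_0$ does not.

\begin{proof}[Proof of Proposition~\ref{prop:Counting}(1)]
We will bound $N_{M_1}(T)$ by numbers of solutions of smooth equations, and these numbers are Borel functions of $(a_1,a_2,\omega)$. By Fubini's theorem it is enough to fix a positive function $m_0$, to take $m=\lambda m_0$, and to prove polynomial growth for almost every $(\lambda,\omega)\in[1,2]\times\R/2\pi\Z$. We may assume that $\omega$ is admissible. Let $P^0$ and $D^0$ be the functions associated with $m_0$, so that $P=\lambda P^0$ and $D=\lambda D^0$. Fix $T\geq2$. The lengths of Type II have already been counted.

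Suppose first that $\nu\geq1$. By Lemma~\ref{lem:Translation}, a closed geodesic of length at most $T$ then has
$$d^2=p(\omega):=|\nu Y_j(\omega)+v|^2$$
for one of $O(T^4)$ triples $(\nu,j,v)$, with $1\leq j\leq4$ and $\nu,|v|\leq CT$. By \eqref{eqn:Norms}, $p$ is a trigonometric polynomial of degree two, and $p'(\omega)=e^{-2i\omega}Q(e^{i\omega})$ for a quartic polynomial $Q$ whose leading coefficient has modulus at least $1/2$. If $|p'(\omega)|<T^{-20}$, then $e^{i\omega}$ lies within $2T^{-5}$ of a root of $Q$. So there is a set $B_T\subset\R/2\pi\Z$ of measure $O(T^{-1})$ outside of which
\begin{equation}\label{eqn:Good}
|p'(\omega)|\geq T^{-20}\quad\text{for all of these triples.}
\end{equation}
In particular, $p>0$ outside $B_T$. Note also that $p\leq CT^2$, and that $p$ takes each value at most four times.

\emph{Type I.} The curve $(1/f_1,1/f_2)$ is immersed. Let $\mathfrak n:S\to\R/\pi\Z$ be the angle of its normal line. A point $r$ is critical for $E_{\nu,d}$ exactly when $\mathfrak n(r)=\arctan(p/\nu^2)$. By the area formula, $\int\#\mathfrak n^{-1}(\xi)\,d\xi=\int_S|\mathfrak n'|<\infty$. The map $\omega\mapsto\arctan(p(\omega)/\nu^2)$ is at most four-to-one. Outside $B_T$ its derivative has modulus $\nu^2|p'|/(\nu^4+p^2)\geq cT^{-24}$. So the number of critical points has integral $O(T^{24})$ over the complement of $B_T$. The sum over all triples is $O(T^{28})$.

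\emph{Type III.} Fix $q\leq CT$. By \eqref{eqn:TypeIII}, we must count the points $(\phi,k)$ with $P^0\leq T$ and
$$D^0(\phi,k)=\Xi(\lambda,\omega):=\frac{\big(\nu,\sqrt{p(\omega)}\,\big)}{q\lambda}.$$
The map $\Xi$ is at most four-to-one. By \eqref{eqn:Good}, for $\omega\notin B_T$ its Jacobian has modulus
$$\frac{\nu\,|p'|}{2\sqrt p\,q^2\lambda^3}\geq cT^{-23}.$$
By Lemma~\ref{lem:Area}, the number of solutions has integral $O(T^{25})$ over $\{(\lambda,\omega):\omega\notin B_T\}$. The sum over all triples and all $q$ is $O(T^{30})$.

Now suppose that $\nu=0$. Then $x=0$ and $d=|v|$, and $d>0$ for Types I and III. There are $O(T^3)$ such values of $d$. Each gives two lengths of Type I, because $f_2$ has two critical points. For Type III we have $\phi=\pi/2$ and $D^0_2(\pi/2,k)=d/(q\lambda)$. The right side is strictly monotone in $\lambda$, with derivative at least $c/T$ in modulus. By Lemma~\ref{lem:Area}, the number of solutions with $P^0\leq T$ has integral $O(T^2)$ in $\lambda$. The sum over $d$ and $q$ is $O(T^6)$.

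Altogether, for $\omega\notin B_T$ the number $N_{M_1}(T)$ is bounded by a function of $(\lambda,\omega)$ whose integral is $O(T^{30})$. So $N_{M_1}(T)\leq T^{31}$ outside a set of parameters of measure $O(T^{-1})$. Letting $T$ run through the powers of two and applying the Borel--Cantelli lemma, we conclude that $N_{M_1}(T)=O(T^{31})$ for almost every $(\lambda,\omega)$.
\end{proof}

\subsection{Discreteness for $M_2$}\label{SubSec:Discrete}

\begin{proof}[Proof of Proposition~\ref{prop:Counting}(2)]
By Lemma~\ref{lem:Translation}, the set $\mathscr D_2$ is locally finite, and it does not depend on $(a_1,a_2)$. So there are finitely many lengths of Type II in $(0,T]$. The same holds for Type I, because $f$ is tame. For Type III, fix $(\nu,d)\in\mathscr D_2\setminus\{0\}$ and $q\geq1$, and put $\xi=(\nu,d)/q$. There are countably many such $\xi$. It therefore suffices to show that, for almost every $(a_1,a_2)$, the set
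$$\mathcal Z_T=\{(\phi,k)\in[0,\pi/2]\times[0,1):P\leq T,\ D=\xi\}$$
is finite for all $T$. By Lemma~\ref{lem:Area} this set is compact.

We first exclude $k=0$. Let $r_0$ be the minimum point of $V_\phi$. By \eqref{eqn:Elliptic},
$$D(\phi,0)=b(\phi)\,m(r_0)\,\big(f_1(r_0)\cos\phi,\ f_2(r_0)\sin\phi\big),$$
where $b(\phi)>0$ does not depend on $m$. If this vector is proportional to $\xi$, then $V_\phi'(r_0)=0$ gives $E_{\nu,d}'(r_0)=0$. Since $f$ is tame, this leaves finitely many possibilities for $r_0$, and each of them determines $\phi$. For each such $\phi$, the equation $D(\phi,0)=\xi$ prescribes the value of $a_1f_1(r_0)+a_2f_2(r_0)$. So $\mathcal Z_T$ misses $\{k=0\}$ unless $(a_1,a_2)$ lies on one of finitely many lines.

Next let $k>0$. If $\nu$ and $d$ are positive, every solution has $0<\phi<\pi/2$. The derivative of $D$ with respect to $(a_1,a_2)$ is
$$\begin{pmatrix}\cos\phi&0\\0&\sin\phi\end{pmatrix}\left(2\int_{\{V_\phi<h\}}\frac{f_if_j\,dr}{\sqrt{h-V_\phi}}\right)_{i,j=1,2}.$$
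An oval contains no line segment, so $f_1$ and $f_2$ are linearly independent on every interval. Hence this matrix is invertible. By the parametric form of Sard's theorem, for almost every $(a_1,a_2)$ the vector $\xi$ is a regular value of $D$ on $(0,\pi/2)\times(0,1)$, and so its preimages are isolated.

If $\nu=0$, then $\phi=\pi/2$ and we are left with the scalar equation $D_2(\pi/2,k)=d/q$. Since $\partial D_2/\partial a_1>0$, the same argument applies. The case $d=0$ is symmetric. In every case $\mathcal Z_T$ is compact and discrete for almost every $(a_1,a_2)$, and hence finite.
\end{proof}

\section{Constructing the Ovals}\label{Sec:Ovals}

We start from the circle $(f_1-3)^2+(f_2-3)^2=2$, which osculates the hyperbola $1/f_1+1/f_2=1$ at $(2,2)$. Near this point we use $w=1/f_2-1/2$ as a coordinate on the circle and write
$$\frac1{f_1}+\frac1{f_2}=1+\Phi_0(w).$$
Substituting $(f_1,f_2)=(3+z-\sqrt{1-z^2},\,3-z-\sqrt{1-z^2})$ gives $\Phi_0=-z^4/8+O(z^5)$ and $w=z/4+O(z^2)$. Thus $\Phi_0$ is real analytic and
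$$\Phi_0(w)=-32w^4+O(w^5).$$

We will replace $\Phi_0$ by a smooth function $\Phi$ that agrees with it outside a small interval $[-\epsilon,\epsilon]$. Being an oval is a $C^2$-open condition. So there is an $\epsilon_0>0$ such that the new curve is an oval whenever $\epsilon\leq\epsilon_0$ and $\|\Phi-\Phi_0\|_{C^2}\leq\epsilon_0$. On the modified arc,
\begin{equation}\label{eqn:OnArc}
E_{\nu,d}=\nu^2\big(1+\Phi(w)\big)+(d^2-\nu^2)\big(w+\tfrac12\big).
\end{equation}

\subsection{Prescribing a Compact Set of Critical Values}
The following argument is the standard way of realizing a set with rapidly decreasing gaps as a set of critical values (cf.\ \cite{BN}). We need to keep track of the $C^2$ norm.

\begin{proof}[Proof of Lemma~\ref{lem:OvalCantor}]
Multiplying $\Phi_0$ by a cutoff function at scale $\epsilon$, we obtain a function $\Phi_1$ that vanishes on $[-\epsilon/2,\epsilon/2]$, agrees with $\Phi_0$ outside $[-\epsilon,\epsilon]$, and satisfies $\|\Phi_1-\Phi_0\|_{C^2}=O(\epsilon^2)$. Fix $\epsilon\leq\epsilon_0$ so that this norm is at most $\epsilon_0/2$.

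After increasing $A$ by one, we may assume $0\in\Sigma$. Let $\gamma_1\geq\gamma_2\geq\cdots$ be the lengths of the \emph{gaps} of $\Sigma$, that is, of the bounded components of $\R\setminus\Sigma$. The left endpoints of the first $i$ gaps lie in $\Sigma$ and are at least $\gamma_i$ apart, so $i\leq2\cov(\Sigma,\gamma_i)$. It follows that $\gamma_i=O(i^{-l})$ for every $l$, and that $\gamma_i\leq(2A)^8i^{-8}$. Since also $\gamma_i\leq\delta$, we get
\begin{equation}\label{eqn:Gaps}
i^4\gamma_i\leq(2A)^4\sqrt\delta .
\end{equation}

Put $\eta_i=\epsilon/(10i^2)$, so that $\sum\eta_i<\epsilon/5$. For $\sigma\in\Sigma$ let $w_\sigma=-\epsilon/4+\sum\eta_i$, where the sum is over the gaps to the left of $\sigma$. If the $i$-th gap is $(\sigma,\sigma')$, put $J_i=(w_\sigma,w_{\sigma'})$. The intervals $J_i$ are disjoint, have lengths $\eta_i$, lie in $[-\epsilon/4,-\epsilon/20]$, and contain none of the points $w_\sigma$. Fix a smooth function $b$ supported in $(0,1)$ with integral one. For $w\leq0$ define
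$$\Psi(w)=\int_{-\infty}^w\sum_i\frac{\gamma_i}{\eta_i}\,b\Big(\frac{u-\inf J_i}{\eta_i}\Big)\,du,$$
and extend $\Psi$ to an even function. The series converges in $C^\infty$ because the $\gamma_i$ decrease rapidly, and $\Psi$ is constant near $0$. So $\Psi$ is smooth and is supported in $[-\epsilon/4,\epsilon/4]$. By \eqref{eqn:Gaps}, $\|\Psi\|_{C^2}\leq C(A,\epsilon)\sqrt\delta$, which is at most $\epsilon_0/2$ for small $\delta$. Thus $\Phi=\Phi_1+\Psi$ defines an oval.

For $\sigma\in\Sigma$ we have $\Psi'(w_\sigma)=0$, and $\Psi(w_\sigma)$ is the total length of the gaps to the left of $\sigma$. This equals $\sigma$, because $\Sigma$ has measure zero and $\min\Sigma=0$. By \eqref{eqn:OnArc}, $1+\sigma$ is a critical value of $E_{1,1}$.
\end{proof}

\subsection{Prescribing Large Finite Clusters}

\begin{proof}[Proof of Lemma~\ref{lem:OvalGrowth}]
We construct $\chi=-\Phi'$ on $[-\epsilon,\epsilon]$, for a small $\epsilon$. Put
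$$\chi_0=-\Phi_0'=128w^3+O(w^4),\qquad c_j=4\pi^2/\nu_j^2,\qquad I_j=[2\cdot4^{-j},3\cdot4^{-j}].$$
Let $j_0$ be large in terms of $\epsilon$. For $j\geq j_0$, set
$$\chi=c_j+\delta_jb_j\quad\text{on } I_j.$$
Here $b_j\geq0$ consists of $Z_j+1$ adjacent smooth bumps that fill $I_j$, each strictly increasing and then strictly decreasing, and flat at its ends. The constant $\delta_j>0$ is so small that $\|\delta_jb_j\|_{C^j}\leq c_j$. Between $I_{j+1}$ and $I_j$, let $\chi$ increase strictly from $c_{j+1}$ to $c_j$ by a rescaled copy of a fixed smooth step function with flat ends. Near $I_j$ the $l$-th derivative of $\chi$ is $O(4^{jl}c_j)$, and this tends to zero as $j\to\infty$. So $\chi$ remains smooth if we put $\chi(0)=0$ and $\chi(w)=-e^{-1/w^2}$ for $-4^{-j_0}\leq w<0$.

For large $j_0$ we can extend $\chi$ smoothly to $[-\epsilon,\epsilon]$ so that it is strictly increasing on each of the two remaining intervals, agrees with $\chi_0$ for $|w|\geq\epsilon/2$, and satisfies $|\chi|=O(\epsilon^3)$ and $|\chi'|=O(\epsilon^2)$. The integrals of $\chi$ and $\chi_0$ over $[-\epsilon,\epsilon]$ then differ by $O(\epsilon^4)$. We make them equal by adding a multiple of a rescaled bump function that is supported on $[\epsilon/2,3\epsilon/4]$ and is real analytic in the interior of this interval. The correction has $C^1$ norm $O(\epsilon^2)$. It creates only finitely many critical points, because $\chi_0'>0$ at the two ends of its support. Now $\chi=-\Phi'$ for a function $\Phi$ that agrees with $\Phi_0$ outside $[-\epsilon,\epsilon]$, and $\|\Phi-\Phi_0\|_{C^2}=O(\epsilon^2)$. For small $\epsilon$ we obtain an oval.

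Outside any neighborhood of $0$, the function $\chi$ has finitely many intervals of strict monotonicity. Near $0$ it is continuous and vanishes only at $0$. So $\chi$ takes each value finitely many times. By \eqref{eqn:OnArc}, every $E_{\nu,d}$ has finitely many critical points on the modified arc. On the rest of the oval, $E_{\nu,d}$ agrees with a non-constant real analytic function on the original circle. Hence the oval is tame.

Finally, on $I_j$ Equation~\ref{eqn:OnArc} gives
$$\frac{d}{dw}E_{\nu_j,d_j}=\nu_j^2(c_j-\chi)=-\nu_j^2\delta_jb_j.$$
So $E_{\nu_j,d_j}$ is strictly decreasing on $I_j$ and has $Z_j$ critical points in its interior. The corresponding critical values are distinct, and for large $j$ they are at most $4\nu_j^2$.
\end{proof}

\appendix

\section{Root Data}\label{App:Roots}

For $G_1=\U(3)$, the point $(\theta_1,\theta_2,\theta_3)\in\R^3/2\pi\Z^3$ corresponds to the matrix $\diag(e^{i\theta_1},e^{i\theta_2},e^{i\theta_3})$. The metric is given by $-\operatorname{tr}(XY)$. The positive roots are $e_i-e_j$ with $i<j$, and $W_1$ is the group of permutations of the coordinates.

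For $G_2$ we identify $\Sp(1)$ with $\SU(2)$. The point $(\theta_1,\theta_2,\theta_3)$ corresponds to the pair consisting of $\diag(e^{i\theta_1},e^{-i\theta_1})$ and the block diagonal rotation through the angles $\theta_2$ and $\theta_3$. The metric is given by $-\frac12\operatorname{tr}(XY)$ on each factor. The positive roots are $2e_1$ and $e_2\pm e_3$. They are mutually orthogonal, and the three reflections in them generate $W_2\simeq\Z_2^3$.

In both cases the weight lattice is $\Z^3$, we have $|\rho_i|^2=2$, and the positive roots take the values $1,1,2$ on $\rho_i$. In Table~\ref{tab:Weyl}, the last column gives the vector $Y_j$ that agrees with $s\rho_i+t\,w\rho_i$ up to a signed permutation.

\begin{table}[ht]
\begin{tabular}{|c||c|c|c|c|}\hline
 & $w\rho_i$ & $\sgn(w)$ & $s\rho_i+t\,w\rho_i$ & \\ \hline\hline
$G_1$ & $(1,0,-1)$ & $+$ & $(s+t,0,-s-t)$ & $Y_1$\\
 & $(-1,0,1)$ & $-$ & $(s-t,0,t-s)$ & $Y_2$\\
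 & $(0,1,-1)$ & $-$ & $(s,t,-s-t)$ & $Y_3$\\
 & $(1,-1,0)$ & $-$ & $(s+t,-t,-s)$ & $Y_3$\\
 & $(0,-1,1)$ & $+$ & $(s,-t,t-s)$ & $Y_4$\\
 & $(-1,1,0)$ & $+$ & $(s-t,t,-s)$ & $Y_4$\\ \hline
$G_2$ & $(1,1,0)$ & $+$ & $(s+t,s+t,0)$ & $Y_1$\\
 & $(-1,-1,0)$ & $-$ & $(s-t,s-t,0)$ & $Y_2$\\
 & $(1,0,\pm1)$ & $-$ & $(s+t,s,\pm t)$ & $Y_3$ (twice)\\
 & $(-1,0,\pm1)$ & $+$ & $(s-t,s,\pm t)$ & $Y_4$ (twice)\\
 & $(1,-1,0)$ & $+$ & $(s+t,s-t,0)$ & $Y_0$\\
 & $(-1,1,0)$ & $-$ & $(s-t,s+t,0)$ & $Y_0$\\ \hline
\end{tabular}
\medskip
\caption{The Weyl orbits of $\rho_1$ and $\rho_2$}\label{tab:Weyl}
\end{table}

\end{document}
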